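\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\df}[1]{\textbf{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{Universality for Polluted and Multi-stage Bootstrap Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which monotone cellular automata on $\Z^d$, $d\ge2$, are able to grow through sparse random obstacles. Sites are initially occupied with probability $p$ and permanently closed with probability $q$, and occupation spreads according to an arbitrary finite update family. Let $\nu$ be the largest codimension attained by the intersection of the cone of stable directions with a closed half-space. We prove that $\nu$ divides all update families into three classes, according to the behavior of the final density as $p$ and $q$ tend to $0$. If $\nu\ge2$, the density tends to $1$ however small $p$ is compared to $q$. If $\nu=1$, there is a transition from $1$ to $0$ at $q=p^{\Theta(1)}$. If $\nu=0$, the density tends to $0$. No symmetry is assumed. We also show that $\nu$ governs the non-monotone dynamics in which several colors grow on one another in succession, when their densities are well separated. In particular, we answer a question of Fang, Gravner and Sivakoff on multicolor rules.
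\end{abstract}

\section{Introduction}

\subsection{Background and setup}

The large-scale behavior of a monotone growth rule started from sparse random seeds can be read off from its action on half-spaces. This universality principle was established in the plane in \cite{BSU,BBPS,BDMS}, and in all dimensions by Balister, Bollob\'as, Morris and Smith \cite{BBMS1,BBMS2,BBMS3}. Here we prove a theorem of this kind for growth among random obstacles. We then apply it to growth in several stages, where the dynamics produces its own obstacles.

Let $d\ge 2$. An \df{update family} $\cU$ is a finite collection of finite nonempty subsets of $\Z^d\setminus\{0\}$. In \df{polluted $\cU$-bootstrap percolation}, the sites of $\Z^d$ are independently declared occupied with probability $p>0$, closed with probability $q$, and empty otherwise. Then, in discrete time:
\begin{itemize}
\item[(P1)] an empty site $x$ becomes occupied if $x+X$ is entirely occupied for some $X\in\cU$;
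\item[(P2)] occupied and closed sites never change.
\end{itemize}
We write $\phi(p,q)$ for the probability that the origin is eventually occupied. The \df{stable cone} of $\cU$ is
\[
\cS=\{u\in\R^d:\text{ every }X\in\cU\text{ contains a }z\text{ with }\ip zu\ge0\}.
\]
It is a finite union of polyhedral cones, and its unit vectors are the outer normals of the half-spaces that do not grow. We define the \df{codimension} of $\cU$ by
\begin{equation}\label{eq:nu}
\nu=\nu(\cU)=d-\min_{e\ne0}\ \dim\{u\in\cS:\ip ue\ge0\}.
\end{equation}
The families with $\nu=0$ are those called subcritical in the papers above. For the nearest-neighbor rule with threshold $r\le d$, standard or modified, $\cS$ consists of the vectors with fewer than $r$ nonzero coordinates, so $\nu=d-r+1$.

Pollution has mostly been studied for nearest-neighbor rules. Gravner and McDonald \cite{GM} found a transition at $q\asymp p^2$ when $d=r=2$; see \cite{GHLS} for the modified rule. For $d=r=3$ the transition is at $q=p^{3+o(1)}$, and for every $d=r$ growth is stopped when $q\ge Cp^d$ \cite{GHS,DYZ}. Morris \cite{Mor} conjectured that for $r<d$ a small fixed $q$ never stops the growth. Gravner and Holroyd \cite{GH} proved this for $r=2$, and it is reported in \cite{DYZ} that Gravner, Hartarsky, Holroyd, Sivakoff and Szab\'o are preparing a proof for all $r$. More general planar rules were considered in \cite{GG} and by Ghosh. We know the latter work only through its description in \cite{GHLS}, and claim no priority for the planar polluted model. We are not aware of results for general polluted families in any dimension $d\ge3$.

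Fang, Gravner and Sivakoff \cite{FGS} introduced two-stage bootstrap percolation, and proposed extending it to general rules and to more colors. Given update families $\cU_1,\dots,\cU_m$, the \df{multi-stage dynamics} $\xi_t\in\{0,\dots,m\}^{\Z^d}$ is as follows:
\begin{itemize}
\item[(M)] a site $x$ in state $i-1$ changes to state $i$ if $x+X$ is entirely in state $i$ for some $X\in\cU_i$; no other changes occur.
\end{itemize}
The initial states are independent, and state $i\ge1$ has probability $p_i>0$, where $\sum_i p_i\le1/2$. This process is not monotone. Later colors obstruct earlier ones, and the sites that an earlier color misses obstruct all later ones. It is shown in \cite{FGS} that, for planar threshold $2$ with $m=2$ and $p_2$ very small, color $2$ takes over under the standard rule but not under the modified one. As these two rules have the same stable cone, it was unclear whether any universality survives in this setting.

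\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\cU$ be any update family on $\Z^d$.
\begin{itemize}
\item[(a)] If $\nu\ge2$, then $\phi(p,q)\to1$ as $q\to0$, uniformly in $p>0$.
\item[(b)] If $\nu=1$, there are constants $c,C>0$ such that, as $p\to0$,
\[
\phi(p,q)\to\begin{cases}1&\text{if }q\le p^C,\\ 0&\text{if }q\ge p^c.\end{cases}
\]
\item[(c)] If $\nu=0$, then $\phi(p,q)\to0$ as $p\to0$, uniformly in $q\ge0$.
\end{itemize}
\end{theorem}

Part (c) is known \cite{BBMS2,HS}, as is the case $q=0$ of (a) and (b) \cite{BBMS1}. Our proof does not use these results. The nearest-neighbor case of (a) is the statement conjectured by Morris.

The division between (a) and (b) cuts across the unpolluted universality classes. For example, consider on $\Z^3$ the threshold $2$ rule, and the planar threshold $2$ rule acting separately in each horizontal plane. Both have critical probability $(\log n)^{-\Theta(1)}$ on a torus of side $n$, but the first has $\nu=2$ and the second has $\nu=1$.

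The occupation statements follow from a quantitative result. We write $\exp_{(k)}$ for the $k$-fold iterated exponential, with $\exp_{(0)}$ the identity.

\begin{theorem}\label{thm:time}
Let $\nu\ge1$ and $\epsilon>0$. There are $\delta,C'>0$ such that the following holds if $p,q\le\delta$ and, when $\nu=1$, also $q\le p^C$ with $C=C(\cU)$. With probability at least $1-\epsilon$, the origin is occupied by time $\exp_{(d-\nu)}(p^{-C'})$ and belongs to an infinite connected set of eventually occupied sites.
\end{theorem}

For threshold $r$ this bound has $r-1$ exponentials, which is the number needed even without pollution (see \cite{BBDM}). Our last theorem concerns the multi-stage dynamics.

\begin{theorem}\label{thm:multi}
Let $m\ge2$ and $\nu_i=\nu(\cU_i)$.
\begin{itemize}
\item[(a)] Suppose that $\nu_1\ge1$ and $\nu_2,\dots,\nu_m\ge2$. Then, for every $\epsilon>0$,
\[
\P(\text{the origin is eventually in state }m)\ge1-\epsilon,
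\]
provided each of $p_2,\dots,p_m$ is small enough in terms of $\epsilon$ and the preceding densities.
\item[(b)] Suppose that $\nu_i=0$ for some $i$, or that for some $i\ge3$ we have $\nu_i=1$ and $p_i\le p_2^C$, with $C$ a large constant. Then the same probability tends to $0$ as $\max(p_1,\dots,p_m)\to0$.
\end{itemize}
\end{theorem}

For small, well-separated densities, the codimensions therefore decide whether the last color wins, except possibly when $\nu_2=1$. The example of \cite{FGS} shows that this exception cannot be removed. Problem 6 of \cite{FGS} asks whether, for the planar threshold $2$ rule, conditions of the form $p_i\ll p_{i-1}^{\gamma_i}$ ensure that the last color wins. By (b), the answer is no for every $m\ge3$. By (a), in contrast, arbitrarily many colors can sweep through $\Z^d$ in turn when the threshold is less than $d$.

\subsection{Organization and main ideas in the proofs}

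Section~\ref{sec:prelim} sets up a multi-scale scheme, in which clusters of bad sites are enclosed in much larger, well-separated holes. Schemes of this type are familiar; see, for example, \cite{DRS,BBPS,DYZ}. The new ingredients are the properties that we pass from one scale to the next.

Instead of building a growing droplet or a surface for it to grow on, we study the set $H$ of sites that are never occupied. At each of its sites we record the dimension of the cone of half-spaces that locally contain $H$. At sites that are not closed, this dimension is at most $d-\nu$.

In Section~\ref{sec:eliminate} we show that any bound $j\le d-2$ on this dimension persists at a larger scale after the holes are deleted from $H$. The reason is that a generic ray misses a set of codimension two. This leaves enough freedom to steer a path in $H$ around an obstacle while it descends in a prescribed direction. Repeating the step makes the effective pollution as rare as we wish.

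In Section~\ref{sec:occupation} we show that, once the pollution is rare enough, the initially occupied sites lower the dimension by one. This is a dual form of the induction on faces that goes back to Schonmann \cite{Sch}. Alternating the two steps, we reach dimension $-1$, at which point nothing is left of $H$.

Section~\ref{sec:prevent} treats $\nu\le1$. On a face whose normal lies in a stable piece of codimension one, growth can only proceed along a lattice line, where closed sites stop it. This makes the process effectively subcritical, and a second steering argument shows that it stays so at all scales. Section~\ref{sec:multi} proves Theorem~\ref{thm:multi}. There we use the fact that the sites missed by one color form a sparse set of the same kind as the pollution allowed in Section~\ref{sec:occupation}. Open problems are collected in Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}

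We write $|\cdot|$ for the Euclidean norm and $t_-=\max(-t,0)$. The ball $B(x,R)$ is the set of sites within distance $R$ of $x$. It has at most $(3R)^d$ elements. For a set $D$, we let $B(D,R)=\bigcup_{x\in D}B(x,R)$. Fix an integer $r_0$ such that all update rules lie in $B(0,r_0)$. Radii denoted by $r$, $R$, $R_k$ or $L$ are always assumed to exceed a large constant. This constant may depend on $d$, the update families and the exponent $\beta$ in use, but not on the initial densities.

The hyperplanes $z^\perp$, $0\ne z\in B(0,r_0)$, divide $\R^d$ into relatively open convex cones, called \df{cells}, on which the signs of all the $\ip z\cdot$ are constant. The cone $\cS$ is a union of cells. A cell that meets a half-space $\{\ip\cdot e\ge0\}$ meets it in a set of the same dimension as the cell. So $e$ attains the minimum in \eqref{eq:nu} exactly when $\ip\cdot e<0$ on each cell of $\cS$ of dimension greater than $d-\nu$. A cell consists of the strictly positive combinations of finitely many integer vectors, so this is a finite system of rational linear inequalities in $e$, some of them strict. \emph{We therefore fix a minimizer $e\in\Z^d\setminus\{0\}$.}

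Our polynomial estimates come from the following integer form of Hoffman's bound \cite{Hof}.

\begin{lemma}[Hoffman]\label{lem:hoffman}
Let $P=\{u\in\R^n:\ip{z_i}u\ge c_i\text{ for all }i\}$ be nonempty, where the $z_i$ are finitely many integer vectors of length at most $R$, and $R\ge n$. Then, for every $w\in\R^n$,
\[
\dist(w,P)\le R^n\max_i\,(\ip{z_i}w-c_i)_-.
\]
\end{lemma}

\begin{proof}
Let $\delta$ be the maximum, and let $u$ be the point of $P$ nearest to $w$. Then $u-w=\sum\lambda_iz_i$ with $\lambda_i\ge0$, where the sum is over linearly independent $z_i$ whose constraints are tight at $u$. Hence $|u-w|^2\le\delta\sum\lambda_i$. These $z_i$ have Gram determinant at least $1$, so each is at distance at least $R^{1-n}$ from the span of the others. Thus $\lambda_i\le R^{n-1}|u-w|$, and $|u-w|\le nR^{n-1}\delta$.
\end{proof}

Set
\[
a=5d+12,\qquad K=2a,\qquad R_k=2^{a^k},\quad\text{so that }R_{k+1}=R_k^a.
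\]
A site $x$ is \df{$R$-crowded} by a set $D$ if $D\cap B(x,R^a/2)$ contains $K$ sites at mutual distances greater than $2R$.

Let $\omega$ be an i.i.d.\ configuration on $\Z^d$ with finitely many states. A random set, given by a translation-covariant function of $\omega$, has \df{range} $R$ if the membership of $x$ is determined by $\omega$ on $B(x,R)$. Its \df{density} is the probability that it contains the origin. A \df{$(k_0,\beta)$-sparse family} is a finite sequence $Q=(Q_k)_{k_0\le k\le k_1}$ in which $Q_k$ has range $R_k$ and density at most $R_k^{-\beta}$. We call $k_1$ its \df{top level}, put $Q_k=\emptyset$ for other $k$, and write $\bigcup Q=\bigcup_kQ_k$. The \df{bad sets} of the family are
\[
D_{k_0}=Q_{k_0},\qquad D_{k+1}=Q_{k+1}\cup\{x:x\text{ is $R_k$-crowded by }D_k\}\quad(k\ge k_0).
\]
A site $x$ is \df{clean} if $B(x,R_{k+2})\cap D_k=\emptyset$ for all $k\ge k_0$.

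\begin{lemma}\label{lem:sparse}
Let $Q$ be $(k_0,\beta)$-sparse with $\beta\ge a^3$. Then $D_k$ has range $R_k$ and density at most $2R_k^{-\beta}$. The origin is clean with probability at least $1-1/R_{k_0}$. If it is clean, it lies in an infinite connected subset of the complement of $\bigcup Q$.
\end{lemma}

\begin{proof}
The range is clear by induction. Sites more than $2R_k$ apart belong to $D_k$ independently. So, inductively, a site is $R_k$-crowded by $D_k$ with probability at most
\[
\bigl(R_{k+1}^{d+1}R_k^{-\beta}\bigr)^K=R_{k+1}^{2a(d+1)-2\beta}\le R_{k+1}^{-\beta}.
\]
This gives the density bound. The origin fails to be clean with probability at most $\sum_{k\ge k_0}R_{k+2}^{d+1-a}\le1/R_{k_0}$.

For the last claim, consider paths that may take diagonal steps. We show that a path in $\bigcup_{i\le k}Q_i$ whose ends are at least $R_k$ apart meets $D_k$. This is trivial for $k=k_0$. Take such a path for $k+1$, starting at $x$. If it avoids $Q_{k+1}$, then by induction, for each $h=1,\dots,K$, it contains a site of $D_k$ whose distance from $x$ is within $2R_k$ of $10hR_k$. Hence $x\in D_{k+1}$, completing the induction.

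If the last claim failed, a circuit in $\bigcup Q$ would surround the origin within a coordinate plane. Let $k\ge k_0$ be minimal such that its diameter is less than $R_{k+1}$. The circuit lies in $B(0,R_{k+1})$ and meets $D_i$ for some $i\ge k$, so the origin is not clean.
\end{proof}

The next lemma encloses bad sites in holes. We will need it for a strongly anisotropic norm.

\begin{lemma}\label{lem:holes}
Let $\Lambda\ge4$, $\ell\ge2R$ and $\ell_i=\Lambda^{2i}\ell$. Let $\|\cdot\|\le|\cdot|$ be a norm such that $\|y\|\le\ell_{2K}$ implies $|y|\le R^{a-2}$. For every $D\subset\Z^d$ there is a collection of pairs $(b,i)$, with $b\in D$ and $0\le i<2K$, whose \df{holes} $\{y:\|y-b\|\le\Lambda\ell_i\}$ and \df{cores} $\{y:\|y-b\|\le2\ell_i\}$ satisfy:
\begin{itemize}
\item[(H1)] distinct holes are at Euclidean distance greater than $2R$;
\item[(H2)] if $x$ is not $R$-crowded by $D$, then every site of $B(x,R^a/4)\cap B(D,R)$ lies in a core.
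\end{itemize}
\end{lemma}

\begin{proof}
Call $(b,i)$ isolated if no $b'\in D$ has $\ell_i<\|b'-b\|\le\ell_{i+1}$. Go through the isolated pairs in order of decreasing $i$. Keep $(b',i')$ unless $\|b'-b\|\le\ell_i$ for a pair $(b,i)$ kept earlier. If $(b,i)$ and a later pair $(b',i')$ are both kept, then $\|b-b'\|>\Lambda^2\ell_i$. Their holes are then more than $(\Lambda^2-2\Lambda)\ell_i\ge2R$ apart, which is (H1). Moreover, $B(b',R)$ lies in a core whenever some pair $(b',i')$ is isolated.

Suppose that $b'\in D\cap B(x,R^a/3)$ belongs to no isolated pair. Then there are $b_i\in D$ with $\ell_i<\|b_i-b'\|\le\ell_{i+1}$ for all $i<2K$. The sites $b_0,b_2,\dots,b_{2K-2}$ show that $x$ is $R$-crowded. This proves (H2).
\end{proof}

\section{Eliminating obstacles}\label{sec:eliminate}

For $H\subset\Z^d$ and $x\in H$, define the polyhedral cone
\[
N_R(H,x)=\{u\in\R^d:\ip eu\ge0,\text{ and }\ip{y-x}u\ge0\text{ for all }y\in H\cap B(x,R)\}.
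\]
We call $x$ \df{$(R,j)$-regular} in $H$ if $\dim N_R(H,x)\le j$. No site is $(R,-1)$-regular. If $x+X$ meets $H$ for every $X\in\cU$, then $N_R(H,x)\subset\cS$. By the choice of $e$,
\begin{equation}\label{eq:base}
(x+X)\cap H\ne\emptyset\text{ for all }X\in\cU\quad\Longrightarrow\quad x\text{ is $(R,d-\nu)$-regular in }H.
\end{equation}
This section proves the following deterministic statement.

\begin{prop}\label{prop:remove}
Let $0\le j\le d-2$. For every $D\subset\Z^d$ there is a set $O\subset B(D,R^{a-2})$ with the following property. Let $H\subset\Z^d$, and let $x\in H\setminus O$ be a site that is not $R$-crowded by $D$. Suppose that every site of $H\cap B(x,R^a/2)$ outside $B(D,R)$ is $(R,j)$-regular in $H$. Then $x$ is $(R^a,j)$-regular in $H\setminus O$.
\end{prop}

\subsection{Free directions}

Let $\mathcal V$ be the finite collection of subspaces of dimension at most $j$ whose orthogonal complements are spanned by vectors in $B(0,R)$. Let $\Sigma$ be their union. The span of a polyhedral cone is the intersection of those defining hyperplanes that contain the cone. So $N_R(H,y)\subset\Sigma$ whenever $y$ is $(R,j)$-regular.

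Call $w\in\R^d$ \df{free} if $\dist(w,\Sigma)>R^d\ip we_-$. Then
\begin{equation}\label{eq:descent}
\text{if $y$ is $(R,j)$-regular and $w$ is free, some $z\in B(0,R)$ has $y+z\in H$ and }\ip zw<0.
\end{equation}
Indeed, otherwise $w$ satisfies every constraint defining $N_R(H,y)$ except perhaps the one involving $e$, and Lemma~\ref{lem:hoffman} shows that $w$ is not free.

Write $y=y'+y_e\hat e$, where $\hat e=e/|e|$ and $y'\perp e$. In this section we use the norm
\[
\|y\|=\max(|y'|,\eta|y_e|),\qquad\eta=R^{-4d-6}.
\]
Its dual norm is $\|v\|_*=|v'|+|v_e|/\eta\ge|v|$.

\begin{lemma}\label{lem:ray}
Let $u\notin\Sigma$ with $\ip ue\ge0$. For every $y\ne0$ there is a $v$ with $\|v\|_*\le2$ and $\ip yv\ge\|y\|/3$ such that $u+sv$ is free for all $s\ge0$.
\end{lemma}

\begin{proof}
Call $v$ admissible if $u+sv$ is free for all $s\ge0$. This holds if $\ip ve\ge0$ and $v$ lies in none of the spaces $V+\R u$, $V\in\mathcal V$. These are proper subspaces, because $j\le d-2$. So admissible vectors are dense in the half-space $\{\ip\cdot e\ge0\}$. If $|y'|\ge\|y\|/2$, take an admissible $v$ sufficiently close to $y'/|y'|$. Otherwise $\eta|y_e|=\|y\|$, and if $y_e>0$ we take one sufficiently close to $\eta\hat e$.

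In the remaining case, $|y'|<\|y\|/2$ and $\eta y_e=-\|y\|$. Any admissible vector of the form
\[
v=v_0-\eta\hat e,\qquad v_0\perp e,\quad|v_0|\le1,
\]
will do, and we now construct one.

For $V\in\mathcal V$, choose linearly independent $z_1,z_2\in V^\perp\cap B(0,R)$. Let $z_V=z_1$ if $z_1\perp e$, and $z_V=\ip{z_1}ez_2-\ip{z_2}ez_1$ otherwise. This is a nonzero integer vector of length at most $2R^3$, orthogonal to both $V$ and $e$. Take a point $\tilde u$ very close to $u$ and on none of the hyperplanes $z_V^\perp$. Change signs so that $\ip{z_V}{\tilde u}>0$ for all $V$. Then $\ip{z_V}u\ge0$ for all $V$.

The system $\ip{z_V}{v_1}\ge1$, $V\in\mathcal V$, is solved by a multiple of $\tilde u$. By Lemma~\ref{lem:hoffman} with $w=0$, it has a solution with $|v_1|\le(2R^3)^d\le R^{3d+1}$. After projecting, we may assume that $v_1\perp e$. Let $v_0=R^{-3d-1}v_1$. For $s>0$ and $V\in\mathcal V$,
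\[
\dist(u+sv,V)\ge\frac{\ip{z_V}{u+sv}}{|z_V|}\ge\frac s2R^{-3d-4}>sR^{-3d-5}\ge R^d\ip{u+sv}e_-.
\]
Since $u$ itself is free, $v$ is admissible.
\end{proof}

\subsection{Steering around a hole}

\begin{proof}[Proof of Proposition~\ref{prop:remove}]
Apply Lemma~\ref{lem:holes} with the norm above, $\Lambda=20$ and $\ell=R^{d+2}$. Its hypothesis holds because $2\ell_{2K}/\eta=2\cdot20^{4K}R^{5d+8}\le R^{a-2}$. Let $O$ be the set of sites in the holes. By (H2), every site of $H\cap B(x,R^a/4)$ outside the cores is $(R,j)$-regular. This includes $x$.

We show that $N_{R^a}(H\setminus O,x)\subset\Sigma$, which suffices. Fix $u\notin\Sigma$ with $\ip ue\ge0$. We must find a site $y\in(H\setminus O)\cap B(x,R^a)$ with $\ip{y-x}u<0$. If no hole is within distance $R$ of $x$, then \eqref{eq:descent} provides one.

Otherwise, let $(b,i)$ give the hole within distance $R$ of $x$. This hole lies within distance $R^a/4$ of $x$, and $\|b-x\|>20\ell_i$. Take $v$ from Lemma~\ref{lem:ray} for the vector $b-x$. Every site $y$ of the core satisfies
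\begin{equation}\label{eq:core}
\ip{y-x}v\ge\tfrac{20}3\ell_i-4\ell_i>R^{d+2}.
\end{equation}

We next build a potential that is positive on the core. Call $s\ge0$ critical if $\ip z{u+sv}=0\ne\ip zv$ for some $z\in B(0,R)$. The critical values cut $(0,\infty)$ into $M\le(3R)^d+1$ open intervals. Choose one point from each, say $s_1<\dots<s_M$, and put $s_0=0$. Each interval $[s_{h-1},s_h]$ contains at most one critical value. Let $\psi$ be the continuous function that vanishes on $(-\infty,0]$, has slope $s_h$ on $[5R(h-1),5Rh]$ for $1\le h\le M$, and has slope $s_M$ thereafter. Define
\[
\Phi(y)=\ip{y-x}u+\psi(\ip{y-x}v).
\]
Since $5RM\le R^{d+2}$, the last term is at least $5Rs_M$ on the core, by \eqref{eq:core}. We are free to take $s_M$ so large that $\Phi>0$ on the core. Note that $\Phi(x)=0$.

We claim that from any $(R,j)$-regular site $y$ there is a step $z\in B(0,R)$ with $y+z\in H$ and $\Phi(y+z)<\Phi(y)$. As $z$ ranges over $B(0,R)$, the argument of $\psi$ stays in an interval of length $4R$, on which $\psi$ has at most one change of slope. So there is a single $h$ such that, for all these $z$,
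\[
\Phi(y+z)-\Phi(y)=\ip z{u+s(z)v}\quad\text{for some }s(z)\in[s_{h-1},s_h].
\]
Let $s$ be the critical value in $[s_{h-1},s_h]$, or any point of this interval if there is none. By \eqref{eq:descent}, there is a $z$ with $y+z\in H$ and $\ip z{u+sv}<0$. The affine function $t\mapsto\ip z{u+tv}$ has no zero in the interval, since a zero would be a critical value different from $s$. It is therefore negative at $s(z)$, proving the claim.

Take such a step from $x$, and keep taking such steps for as long as the current site is in the hole. After the first step $\Phi$ is negative, so the path avoids the core and can always be continued. It never repeats a site, so it ends at some $y\in H$ outside the hole. This site is within distance $2R$ of the hole, so $y\notin O$ by (H1), and $y\in B(x,R^a)$. Finally, $\ip{y-x}u\le\Phi(y)<0$.
\end{proof}

\section{Occupation when $q$ is small}\label{sec:occupation}

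\subsection{Lowering the dimension}

The next lemma is also deterministic. In its applications, $s$ is the center of an initially occupied ball, and large obstacles occur only far from $s$.

\begin{lemma}\label{lem:seed}
Let $0\le j\le d-1$ and $L\ge R$, and let $x$ be $(R,j)$-regular in $H$. Suppose that for every nonzero $f\in B(0,R)$ there is a site $s\in(x-\N f)\cap B(x,L/4)$ such that
\begin{itemize}
\item[(S)] each $y\in H\cap B(x,L/2)$ is $(r,j)$-regular in $H$ for some radius $r$ with $2r^{2d+4}<|y-s|$.
\end{itemize}
Then $x$ is $(L,j-1)$-regular in $H$. For $j=0$ this means that the hypotheses cannot hold.
\end{lemma}

\begin{proof}
Suppose that $N=N_L(H,x)$ has dimension $j$. Let $V$ be its span, let $u$ be a relative interior point of $N$, and put $W=V^\perp$ and $G=H\cap(x+W)$. The cone $N_R(H,x)\supset N$ also spans $V$. As $j<d$, one of its nonzero defining vectors lies in $W$. So we can choose a nonzero $f\in W\cap B(0,R)$, and we choose $f=e$ if $e\in W$. Let $s$ be the corresponding site.

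For $0\le t\le|x-s|$, consider the closed ball of radius $\sqrt t$ with center $c_t=s+tf/|f|\in x+W$. The last of these balls contains $x$. The first misses $G$, as $s\notin H$ by (S). Let $t>0$ be the first time at which the ball contains a site $y\in G$. Put $\rho=\sqrt t$ and $w=(y-c_t)/\rho$. Then $w$ is a unit vector in $W$, and no site of $G$ is closer to $c_t$ than $y$ is. The function $t\mapsto|y-c_t|^2-t$ has nonpositive derivative at this first zero, so
\begin{equation}\label{eq:touch}
\ip wf\ge-|f|/(2\rho).
\end{equation}
We have $y\in B(x,L/2)$, so (S) provides a radius $r$. As $|y-s|\le\rho^2+\rho$, we get $\rho\ge r^{d+2}$. In particular, $B(y,r)\subset B(x,L)$.

Let $Z=\{e\}\cup\{z\in B(0,r):y+z\in H\}$ be the set of vectors defining $N_r(H,y)$. Since $y-x\perp V$, we have $N\subset N_r(H,y)$. Regularity of $y$ then gives $N_r(H,y)\subset V$. Each $z\in Z\setminus W$ is nonnegative and not identically zero on $N$, so $\ip zu>0$. Consequently, if $\ip zv\ge0$ for all $z\in Z\cap W$, then $u+\epsilon v\in N_r(H,y)$ for small $\epsilon>0$, and so $v\in V$. In other words, the cone defined by $Z\cap W$ is exactly $V$.

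As $\dist(w,V)=1$, Lemma~\ref{lem:hoffman} yields a $z\in Z\cap W$ with $\ip zw\le-r^{-d}$. If $e\in W$, then $\ip ew>-r^{-d}$ by \eqref{eq:touch}. Thus $z\ne e$, and so $y+z\in G$. But
\[
|y+z-c_t|^2\le\rho^2-2\rho r^{-d}+r^2<\rho^2,
\]
which contradicts the choice of $y$.
\end{proof}

\subsection{Covering the sites that are never occupied}

Let $A$ be a random set of range $0$, and let $Q$ be a sparse family. Call an event \df{favorable} if its indicator is a function of $(A,Q)$ that is increasing in $A$ and decreasing in each $Q_k$. Given a positive function $\pi$, we call $(A,Q)$ \df{$\pi$-tolerant} if
\[
\P(E\cap\{B(s,\rho)\subset A\})\ge\pi(\rho)\,\P(E)
\]
for all $s$, $\rho$ and favorable $E$. A family $Q'$ is \df{derived} from $(A,Q)$ if all events $\{x\notin Q'_k\}$ are favorable. In that case $(A,Q')$ inherits $\pi$-tolerance, and a family derived from $(A,Q')$ is also derived from $(A,Q)$. Finally, let
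\[
g(k)=2+\min\{n\ge k:R_n\ge1/\pi(2R_k^{2d+4})\},
\]
and write $g^{(i)}$ for the $i$th iterate of $g$.

\begin{prop}\label{prop:cover}
Let $-1\le j\le d-2$ and $\beta\ge1$, and let $k_0$ be large in terms of $d$, $e$ and $\beta$. Let $Q$ be $(k_0,a^{3j+6}\beta)$-sparse with top level $k_1$, and let $(A,Q)$ be $\pi$-tolerant. Then there is a $(k_0,\beta)$-sparse family $Q^*$, derived from $(A,Q)$, such that the following holds for every $\omega$ and every set $H$:
\begin{quote}
if $H\cap A=\emptyset$ and all sites of $H$ outside $B(\bigcup Q,R_{k_0})$ are $(R_{k_0},j)$-regular in $H$, then $H\subset\bigcup Q^*$.
\end{quote}
The top level of $Q^*$ is at most $1+\max(k_1,g^{(j+1)}(k_0))$.
\end{prop}

The essential point is that neither $k_0$ nor the exponents depend on $\pi$.

\begin{proof}
We use induction on $j$. For $j=-1$, take $Q^*_{k+1}=B(Q_k,R_{k_0})$. Now let $j\ge0$, and put
\[
\beta'=a^{3j+6}\beta,\qquad\rho=2R_{k_0}^{2d+4},\qquad n=g(k_0)-2.
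\]
Let $D_k$ be the bad sets of $Q$.

\smallskip\noindent\emph{Step 1: deleting holes.}
Let $H$ be as in the statement. Set $H_{k_0}=H$ and $H_{k+1}=H_k\setminus O_k$, where $O_k\subset B(D_k,R_k^{a-2})$ is given by Proposition~\ref{prop:remove} for $D_k$ and $R_k$. That proposition shows, by induction on $k$, that
\begin{equation}\label{eq:invariant}
\text{every site of $H_k$ farther than $R_k$ from }D_k\cup\bigcup_{i>k}Q_i\text{ is $(R_k,j)$-regular in }H_k.
\end{equation}
Indeed, a site satisfying the condition at level $k+1$ is not $R_k$-crowded by $D_k$, and is farther than $R_{k+1}$ from every $Q_i$ with $i>k$.

\smallskip\noindent\emph{Step 2: finding nuclei.}
Call $s$ a \df{nucleus} if $B(s,\rho)\subset A$ and $B(s,R_{k+2})\cap D_k=\emptyset$ for $k_0\le k<n$. This event is favorable and is determined by $\omega$ on $B(s,2R_{n+1})$. By Lemma~\ref{lem:sparse} and tolerance, its probability is at least $\pi(\rho)/2\ge1/(2R_n)$.

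Let $F$ be the set of $x$ such that, for some nonzero $f\in B(0,R_n)$, none of the sites
\[
x-5iR_{n+1}f,\qquad1\le i\le R_{n+1},
\]
is a nucleus. For fixed $f$, these sites lie in $B(x,R_{n+2}/4)$ and are nuclei independently. So $F$ has range $R_{n+2}$ and density at most $R_n^{d+1}\exp(-R_{n+1}/(2R_n))\le R_n^{-\beta'}$. Define
\[
Q'_{n+2}=F\cup D_n\cup Q_{n+1}\cup Q_{n+2},\qquad Q'_k=Q_k\quad(k>n+2).
\]
The first of these sets has density at most $5R_n^{-\beta'}\le R_{n+2}^{-2\beta'/a^3}$. Thus $Q'$ is $(n+2,a^{3j+3}\cdot2\beta)$-sparse. It is derived from $(A,Q)$.

\smallskip\noindent\emph{Step 3: lowering the dimension.}
Let $L=R_{n+2}$, and let $x\in H_n$ lie outside $B(\bigcup Q',L)$. We claim that $x$ is $(L,j-1)$-regular in $H_n$. By \eqref{eq:invariant}, all sites of $H_n\cap B(x,L/2)$ are $(R_n,j)$-regular in $H_n$. As $x\notin F$, the claim follows from Lemma~\ref{lem:seed} with $R=R_n$, once we verify (S) for $H_n$ and any nucleus $s$.

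Let $y\in H_n\cap B(x,L/2)$. Since $y\notin A$, we have $|y-s|>\rho$. So there is a largest $k\in[k_0,n]$ with $|y-s|>2R_k^{2d+4}$. We show that $r=R_k$ works. This is clear if $k=n$. Otherwise
\[
|y-s|\le2R_{k+1}^{2d+4}\le R_{k+2}/2,
\]
so $\dist(y,D_i)>R_{i+2}/2$ for $k\le i<n$. Also, $y$ is farther than $L/2$ from $D_n$ and from each $Q_i$ with $i>n$. As $Q_i\subset D_i$, \eqref{eq:invariant} shows that $y$ is $(R_k,j)$-regular in $H_k$. None of $O_k,\dots,O_{n-1}$ meets $B(y,R_k)$, so the same is true in $H_n$.

\smallskip\noindent\emph{Step 4: conclusion.}
Apply the induction hypothesis to $Q'$, with $j-1$, $2\beta$ and $n+2$ in place of $j$, $\beta$ and $k_0$. It gives an $(n+2,2\beta)$-sparse family that covers $H_n$. To cover $H\setminus H_n$, add the set $B(D_k,R_k^{a-2})$ at level $k+1$, for each $k_0\le k<n$. This set has range $R_{k+1}$ and density at most $R_{k+1}^{d+1-\beta'/a}\le R_{k+1}^{-\beta}$. The resulting family $Q^*$ does not depend on $H$ and has all the required properties.
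\end{proof}

\subsection{The polluted dynamics}

Now let $A$ be the set of initially occupied sites, and let $H$ be the set of sites that are never occupied. By \eqref{eq:base}, every site of $H$ that is not closed is $(R,d-\nu)$-regular. When $\nu=1$, we must lower the dimension once before Proposition~\ref{prop:cover} applies. This is the only step of the occupation argument that compares $q$ with $p$.

\begin{lemma}\label{lem:first}
Let $\nu\ge1$ and $\beta\ge1$. There is a constant $C_0=C_0(\cU)$ such that the following holds if $L\ge p^{-C_0}$ and $q\le L^{-\beta-d-1}$. There is a set $F$ of range $L$ and density at most $L^{-\beta}$ such that all sites of $H\setminus F$ are $(L,d-2)$-regular in $H$. Making more sites initially occupied does not enlarge $F$.
\end{lemma}

\begin{proof}
Fix a large radius $R=R(\cU)$, and let $\rho=2R^{2d+4}$ and $C_0=2(3\rho)^d$. Put $x$ in $F$ if $B(x,L)$ contains a closed site, or if for some nonzero $f\in B(0,R)$ no site $s\in(x-\N f)\cap B(x,L/4)$ has $B(s,\rho)\subset A$. For $x\in H\setminus F$, Lemma~\ref{lem:seed} applies with $j=d-1$ and $r=R$. A ball $B(s,\rho)$ lies in $A$ with probability at least $p^{C_0/2}\ge L^{-1/2}$. Considering disjoint balls, we see that the density of $F$ is at most $(3L)^dq+C_1\exp(-\sqrt L/C_1)\le L^{-\beta}$, for a constant $C_1=C_1(\cU)$.
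\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
We first choose a $(k_0,a^{3d+3})$-sparse family with the single level $k_0$.

If $\nu\ge2$, let $j=d-\nu$, fix a large $k_0$ with $R_{k_0}\ge1/\epsilon$, and let $Q_{k_0}$ be the set of closed sites. This is sparse as required for all small $q$, whatever the value of $p$.

If $\nu=1$, let $j=d-2$, and let $k_0$ be minimal with $R_{k_0}\ge p^{-C_0}$. For small $p$ we have $1/\epsilon\le R_{k_0}\le p^{-aC_0}$. Let $Q_{k_0}$ be the set $F$ of Lemma~\ref{lem:first} with $L=R_{k_0}$ and $\beta=a^{3d+3}$. The lemma applies if $q\le p^C$ for a suitable $C=C(\cU)$.

In both cases, making a ball initially occupied preserves favorable events. So $(A,Q)$ is $\pi$-tolerant with $\pi(\rho)=p^{(3\rho)^d}$. Proposition~\ref{prop:cover} covers $H$ by a $(k_0,a^3)$-sparse family $Q^*$. By Lemma~\ref{lem:sparse}, with probability at least $1-\epsilon$ the origin lies in an infinite connected set disjoint from $\bigcup Q^*$, and hence from $H$.

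Let $k^*$ be the top level of $Q^*$. The event $\{0\notin\bigcup Q^*\}$ is unaffected if we close all sites outside $B(0,R_{k^*})$. On this event, the origin is therefore occupied by the dynamics internal to that ball, and so by time $(3R_{k^*})^d$. For $p\le1/2$ we have
\[
R_{g(k)}\le p^{-R_k^{C_2}}\quad\text{with }C_2=C_2(d).
\]
If $\nu\ge2$, the first application of $g$ to $k_0$ gives a scale polynomial in $1/p$, and each of the other $d-\nu$ adds an exponential. If $\nu=1$, we start at a polynomial scale and apply $g$ exactly $d-1$ times. In both cases $(3R_{k^*})^d\le\exp_{(d-\nu)}(p^{-C'})$.
\end{proof}

As $\phi$ is increasing in $p$, this proves Theorem~\ref{thm:main}(a) and the first half of Theorem~\ref{thm:main}(b).

\section{Preventing the spread when $\nu\le1$}\label{sec:prevent}

We state the result of this section in a form that also applies to the multi-stage dynamics. One should think of $I$ as the set of sites reached by the growth and of $\tau$ as the arrival time.

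\begin{prop}\label{prop:block}
Let $\nu\le1$. There is a $c>0$ such that the following holds for all small $p$. Let $I$ be a random set with a function $\tau:I\to\{0,1,2,\dots\}$, and let $A$ and $J$ be random sets of range $2r_0$. Assume that:
\begin{itemize}
\item[(B1)] $A$ has density at most $p$, and for each $x\in I\setminus A$ there is an $X\in\cU$ with $x+X\subset I$ and $\tau<\tau(x)$ on $x+X$;
\item[(B2)] $J$ has density at least $p^c$, and $B(J,r_0)\cap I=\emptyset$.
\end{itemize}
Then $\P(0\in I)\le p^c$. If $\nu=0$, then (B2) is not needed.
\end{prop}

\subsection{Supported sites}

Let $U$ be a finite set of unit vectors such that every $y\in\R^d$ has $\ip yu\ge0$ for some $u\in U$. Put $\theta(R)=R^{-1/(5K)}$. A \df{$u$-step} at scale $R$ is a move from $x\in I$ to a site $y\in I\cap B(x,R)$ with
\[
\tau(y)<\tau(x)\qquad\text{and}\qquad\ip{y-x}u\ge\theta(R)\,|y-x|.
\]
A sum $z$ of displacements of $u$-steps also satisfies $\ip zu\ge\theta(R)|z|$. We call $x$ \df{$R$-supported} in $I$ if it has a $u$-step at scale $R$ for every $u\in U$.

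\begin{lemma}\label{lem:supported}
Suppose that every site of $I\setminus D$ is $R$-supported in $I$. Then there is a set $O\subset B(D,R^2)$ such that every site of $I\setminus O$ that is not $R$-crowded by $D$ is $R^a$-supported in $I\setminus O$.
\end{lemma}

\begin{proof}
Write $\theta=\theta(R)$. Apply Lemma~\ref{lem:holes} with the Euclidean norm, $\ell=2R$ and $\Lambda=10/\theta$, noting that $\ell_{2K}\le R^2$. Let $O$ be the set of sites in the holes. Fix $u\in U$ and a site $x\in I\setminus O$ that is not $R$-crowded.

We define a path from $x$. Outside the holes, it takes $u$-steps. When it enters the hole of a pair $(b,i)$ at a site $y$, we choose $u'\in U$ with $\ip{y-b}{u'}\ge0$, and take $u'$-steps until it leaves that hole. By (H1), it is then outside all holes. We stop at the first site outside the holes whose distance from $x$ is at least $R^4$. Until then the path stays in $B(x,2R^4)$.

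The path never meets a core. Indeed, at an entry site we have $|y-b|\ge\Lambda\ell_i/2$, and any sum $z$ of $u'$-steps satisfies
\[
|y+z-b|\ge\max(\theta|z|,\ |y-b|-|z|)\ge\theta|y-b|/2>2\ell_i.
\]
By (H2), the path therefore avoids $D$, and the required steps always exist. Since $\tau$ decreases at each step, the path does stop, say at $y^*$.

Fewer than $K$ holes are visited, because $x$ is not $R$-crowded. Retrace the path, and each time it enters a hole, jump to the site following its last visit to that hole. This writes $y^*-x$ as a sum of $u$-steps and fewer than $K$ jumps, each of length at most $3R^2$. Hence
\[
\ip{y^*-x}u\ge\theta|y^*-x|-6KR^2\ge\frac\theta2|y^*-x|\ge\theta(R^a)|y^*-x|.
\]
So the move from $x$ to $y^*$ is a $u$-step at scale $R^a$ in $I\setminus O$.
\end{proof}

\subsection{The initial scale}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
Let $L=p^{-2c}$, with $c$ to be chosen. Call $x$ \df{fenced} if $B(x,L)\cap A=\emptyset$ and, in case $\nu=1$, the set $J$ meets $\{x+tf:t\in\N,\ 1\le t\le L/r_0\}$ for every nonzero $f\in B(0,r_0)$.

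Call a cell of $\cS$ a \df{wall} if its dimension is at least $d-\nu$. By \eqref{eq:nu}, every closed half-space through the origin meets a wall. For a wall $\sigma$, let
\[
Z_\sigma=\{z\in B(0,2L):\ip zu>0\text{ for all }u\in\sigma\}.
\]
This set is nonempty, since it contains a coordinate vector or its negative.

We claim that for every fenced $x\in I$ and every wall $\sigma$, there is a $y\in I$ with $\tau(y)<\tau(x)$ and $y-x\in Z_\sigma$. Since $\sigma\subset\cS$, (B1) lets us move from any site of $I\cap B(x,L)$ to an earlier site of $I$, by a vector $z\in B(0,r_0)$ that is either positive on $\sigma$ or zero on $\sigma$. Make such moves from $x$ until the first positive one. A move of the second kind is possible only if $\dim\sigma=d-1$, and all such moves are then parallel to a single $f\in B(0,r_0)$. By (B2), they cannot pass the balls around the sites of $J$ on the two rays $x\pm\N f$. So they keep us in $B(x,L)$. As $\tau$ decreases, a positive move eventually occurs, and this proves the claim.

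Next we choose $U$. The open cone $\sigma^+=\{u:\ip zu>0\text{ for all }z\in Z_\sigma\}$ contains $\sigma$. So the union of these cones meets every closed half-space through the origin. Its convex hull is open, and therefore contains $0$ by the separation theorem. By Carath\'eodory's theorem and rescaling, there are walls $\sigma_1,\dots,\sigma_h$, with $1\le h\le d+1$, for which the system
\[
u_1+\dots+u_h=0,\qquad\ip z{u_i}\ge1\quad(z\in Z_{\sigma_i},\ 1\le i\le h)
\]
has a solution. By Lemma~\ref{lem:hoffman} in $\R^{dh}$, it has one with all $|u_i|\le(2L)^{d(d+1)}$. Let $U=\{u_i/|u_i|:1\le i\le h\}$. As the $u_i$ sum to zero, every vector has nonnegative inner product with one of them. By the claim, every fenced site of $I$ is $R$-supported as soon as
\[
R\ge(2L)^{5K(d^2+d+1)}.
\]

Let $R_{k_0}$ be the first scale satisfying this inequality. It is at most a fixed power of $L$. Let $Q_{k_0}$ be the set of sites that are not fenced. It has range $R_{k_0}$ and density at most
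\[
(3L)^dp+C_3\exp(-p^cL/C_3),
\]
where $C_3=C_3(\cU)$. If $c$ is small enough, this is at most $R_{k_0}^{-a^3}$ for all small $p$. Let $D_k$ be the bad sets of this one-level family.

Starting from $I_{k_0}=I$, Lemma~\ref{lem:supported} gives sets $I_{k+1}=I_k\setminus O_k$, with $O_k\subset B(D_k,R_k^2)$, such that all sites of $I_k\setminus D_k$ are $R_k$-supported in $I_k$. Suppose that the origin is clean and lies in $I$. Then it lies in every $I_k$, and we can take $R_{k+1}/R_k$ successive steps from it at scale $R_k$. Hence $\tau(0)\ge R_{k+1}/R_k$ for all $k$, which is impossible. By Lemma~\ref{lem:sparse}, $\P(0\in I)\le1/R_{k_0}\le p^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove the two statements in which $\phi\to0$. Apply Proposition~\ref{prop:block} with $I$ the set of eventually occupied sites, $\tau$ the occupation time, $A$ the set of initially occupied sites, and $J$ the set of $y$ for which $B(y,r_0)$ is entirely closed. The density of $J$ is at least $q^{(3r_0)^d}$. So (B2) holds when $q$ is at least a suitable positive power of $p$.
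\end{proof}

\section{Growth in several stages}\label{sec:multi}

\begin{proof}[Proof of Theorem~\ref{thm:multi}(b)]
Let $I$ be the set of sites that are ever in state $i$, let $\tau$ be the first time at which this happens, and let $A$ be the set of sites initially in state $i$. Then (B1) holds for $\cU_i$ with $p=p_i$.

If $i\ge3$, let $J$ be the set of $y$ such that initially $B(y,r_0)$ is in state $0$ and $B(y,2r_0)\setminus B(y,r_0)$ is in state $2$. The sites of this shell are never in state $1$. So the inner ball stays in state $0$ forever, and is disjoint from $I$. The density of $J$ is at least $p_2^{(6r_0)^d}$. Thus (B2) holds if $p_i\le p_2^C$ with $C$ large.

Under either hypothesis, Proposition~\ref{prop:block} gives $\P(0\in I)\to0$. An origin that ends in state $m$ either belongs to $I$ or starts in a state above $i$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}(a)]
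Take independent Bernoulli sets $A_1,\dots,A_m$, where $A_i$ has density $p_i/(1-p_{i+1}-\dots-p_m)$. This density lies in $[p_i,2p_i]$, and we use only these two bounds. Let $\xi^{(i)}$ be the dynamics in which $x$ starts in the largest state $h\le i$ with $x\in A_h$, or in state $0$ if there is none. Then $\xi^{(m)}$ has the law of $\xi$, and state $i$ is terminal for $\xi^{(i)}$.

We prove the following by induction on $i$. Let $\beta\ge1$, and let $k_0$ be large in terms of $\beta$ and the update families. If $p_2,\dots,p_i$ are successively small enough, there is a $(k_0,\beta)$-sparse family $Q^{(i)}$, depending only on $A_1,\dots,A_i$, such that:
\begin{itemize}
\item[(C1)] in every configuration, each site outside $\bigcup Q^{(i)}$ reaches state $i$ in $\xi^{(i)}$;
\item[(C2)] there are numbers $l_1,\dots,l_i\ge0$, with $l_i=0$, such that for any $s$ and $\rho$, adding $B(s,\rho+l_h)$ to $A_h$ for all $h\le i$ does not enlarge any $Q^{(i)}_k$.
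\end{itemize}
The case $i=m$, with $\beta=1$ and $\sum_{k\ge k_0}1/R_k\le\epsilon$, gives the theorem.

For $i=1$, the dynamics is unpolluted $\cU_1$-bootstrap percolation. Apply Lemma~\ref{lem:first} with $q=0$, exponent $a^{3d}\beta$, and $L=R_k$ for some $k\ge k_0$ with $R_k\ge p_1^{-C_0}$. Then apply Proposition~\ref{prop:cover} with $j=d-2$. The resulting family is decreasing in $A_1$. It is $(k,\beta)$-sparse, and so becomes $(k_0,\beta)$-sparse when we add empty levels.

For the step from $i$ to $i+1$, take $Q^{(i)}$ with exponent $2a^{3d}\beta$. The set of configurations with $0\notin\bigcup Q^{(i)}$ is compact. By (C1), it is covered by the increasing open sets $\{\xi^{(i)}_t(0)=i\}$. So there is a deterministic time $T$ by which every site outside $\bigcup Q^{(i)}$ has reached state $i$ in $\xi^{(i)}$. Let
\[
Y=\{x\notin A_i:B(x,r_0T)\cap A_{i+1}\ne\emptyset\}.
\]
Form a family $Q$ by adding $Y$ to $Q^{(i)}$ at some level $k\ge k_0$ with $R_k\ge r_0T$. If $p_{i+1}$ is small enough, $Q$ is $(k_0,a^{3d}\beta)$-sparse.

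Every $x\notin\bigcup Q$ has $\xi^{(i+1)}_T(x)\ge i$. Indeed, either $x\in A_i$, or the dynamics $\xi^{(i)}$ and $\xi^{(i+1)}$ agree at $x$ up to time $T$. Let $H$ be the set of sites that never reach state $i+1$ in $\xi^{(i+1)}$. It is disjoint from $A_{i+1}$. A site $x\in H\setminus\bigcup Q$ is in state $i$ from time $T$ on, so $x+X$ meets $H$ for every $X\in\cU_{i+1}$. By \eqref{eq:base} for $\cU_{i+1}$, such a site is $(R_{k_0},d-2)$-regular in $H$.

It remains to check tolerance. Given $s$ and $\rho$, add $B(s,\rho)$ to $A_{i+1}$, and add $B(s,\rho+r_0T+l_h)$ to $A_h$ for each $h\le i$. This operation does not enlarge the sets $Q^{(i)}_k$, by (C2). Nor does it enlarge $Y$, because all sites within distance $r_0T$ of $B(s,\rho)$ now belong to $A_i$. It therefore preserves every event $E$ that is favorable for $(A_{i+1},Q)$.

The altered configuration has the law of the original one conditioned on the event $\Pi$ that all these balls are already present. Hence $\P(E\cap\Pi)\ge\P(\Pi)\P(E)$. So $(A_{i+1},Q)$ is $\pi$-tolerant for a positive function $\pi$. Proposition~\ref{prop:cover} now gives a $(k_0,\beta)$-sparse family $Q^{(i+1)}$ that covers $H$, which is (C1). This family is derived from $(A_{i+1},Q)$, so the operation above does not enlarge it, which is (C2).
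\end{proof}

\section{Discussion and open problems}\label{sec:open}

\noindent 1. {\it The exponent when $\nu=1$\/}.
Theorem~\ref{thm:main}(b) places the transition between two powers of $p$, and our constants are far from optimal. Is the transition always at $q=p^{\gamma+o(1)}$ for some $\gamma=\gamma(\cU)$? If so, can $\gamma$ be computed from $\cU$?

\bigskip\noindent 2. {\it Occupation times\/}.
Without pollution, the number of exponentials in the critical length is one less than the resistance of $\cU$ \cite{BBMS1,BBMS3}. For families other than the nearest-neighbor ones, this number may be smaller than the $d-\nu$ of Theorem~\ref{thm:time}. Can an arbitrarily small fixed $q$ increase it for a family with $\nu\ge2$?

\bigskip\noindent 3. {\it Polynomially separated colors\/}.
Theorem~\ref{thm:multi}(a) does not give a power law between consecutive densities, so it does not determine the exponent $\gamma_2$ in Problem 5 of \cite{FGS}. For threshold $r$ with $2\le r<d$, color $1$ withstands a small fixed density of static obstacles, so the remaining danger is that color $2$ overtakes it. Comparing nucleation scales suggests $\gamma_2=1$, but we have no proof.

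\bigskip\noindent 4. {\it A second stage with $\nu=1$\/}.
In the case left open by Theorem~\ref{thm:multi}, the outcome depends on how many sites are permanently shielded from color $1$ by small clusters of color $2$. Is there a combinatorial criterion on $(\cU_1,\cU_2)$ that decides it?

\end{document}
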